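\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\En{\mathcal{E}}
\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=15.5pt

\title[Higher rank Clifford indices in positive characteristic]{Higher rank Clifford indices of the general curve in positive characteristic}
\author{Claude}
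\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\geq 4$, defined over an algebraically closed field $k$ of characteristic $p>0$. The Clifford index of a vector bundle $E$ of rank $r$ and slope $\mu(E)$ on $X$ is the number
$$\Cliff(E)=\mu(E)-2\left(\frac{h^0(E)}{r}-1\right).$$
Following H. Lange and P. Newstead \cite{LN}, we let $\Cliff_r(X)$ denote its minimum over the semi-stable bundles of rank $r$ with $\mu(E)\leq g-1$ and $h^0(E)\geq 2r$. Direct sums of line bundles show that $\Cliff_r(X)\leq \Cliff_1(X)\leq (g-1)/2$. If $X$ is general, the Brill--Noether theorem (see \cite{Os} for a proof in any characteristic) says that a special line bundle $L$ with $h^0(L)\neq 0$ satisfies
\begin{equation}\label{eqBN}
\deg L\geq g\left(1-\frac{1}{h^0(L)}\right)+h^0(L)-1,
\end{equation}
whence $\Cliff_1(X)=\lfloor (g-1)/2\rfloor$. A basic problem of higher rank Brill--Noether theory is to find out how much of this survives when the rank is arbitrary, and in particular how small $\Cliff_r(X)$ can become as $r$ grows.

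Over the complex numbers, a conjecture of V. Mercat \cite{Me} predicted that $\Cliff_r(X)$ does not depend on $r$. B. Bakker and G. Farkas \cite{BF} proved it in rank 2 for a general curve. It fails in rank 2 for special curves \cite{FO}, and in rank 3 for the general curve of genus 9 or 11 \cite{LMN}. The best bounds we know of that hold in all ranks are due to S. Feyzbakhsh and C. Li \cite{FL}, who specialize $X$ to a curve on a K3 surface. They show that $\Cliff_r(X)\geq 2\sqrt{g}-O(1)$, and that a semi-stable bundle of slope at most $g-1$ has $h^0(E)/r\leq g/4+O(1)$. For curves on K3 surfaces, these orders of magnitude are attained. Bounds of the second kind also govern stability conditions on coherent systems (see \cite{Vi}).

In characteristic $p$, the Clifford theorem of \cite{BGN} gives $\Cliff_r(X)\geq 0$. The complex results spread out only for $p$ large with respect to $g$ and $r$, since a bundle need not lift to characteristic 0 together with its sections. For fixed $p$, we know of no lower bound for $\inf_r\Cliff_r(X)$ that tends to infinity with $g$.

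Over $\mathbb{C}$, there is also an analytic way to bound degrees from below. P. Li and S.-T. Yau \cite{LY} bounded the gonality in terms of the first eigenvalue of the Laplacian, and C. Arezzo, A. Ghigi and A. Loi \cite{AGL} extended this to maps into Grassmannians. In rank 1, the eigenvalues of the dual graph of a degeneration can play the same role in any characteristic \cite{CKK}. In higher rank, the method rests on the positivity of hermitian forms, and the inequality it would need is false in characteristic $p$ for some expander graphs (Remark \ref{rkexpanders}).

In this work, we let $X$ degenerate in two different ways. The first limit is built from a fibre product of double covers of $\P^1$, where the sections of $E$ can be counted by bounding the degrees of the subbundles of a direct image. The second is a union of projective lines whose dual graph comes from a triangulation of a quaternionic hyperbolic manifold $M$. There, the sections of a semi-stable sheaf give a map from $M$ to a Euclidean building, whose energy is controlled by the slope. K. Corlette's Bochner formula \cite{Co} and the regularity theory of M. Gromov and R. Schoen \cite{GS} bound this energy from below, independently of the building and hence of the rank.

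Together, the two degenerations give our main result.

\begin{theorem}\label{thmmain}
There are absolute constants $c>0$ and $g_0$ such that, for every $p$, every $g\geq g_0$ and every $r\geq 1$, a general curve $X$ of genus $g$ over $k$ has the following properties.\\
(1) Every semi-stable bundle $E$ of rank $r$ on $X$ with $h^0(E)\neq 0$ satisfies
$$\mu(E)\geq c\,g\left(1-\frac{r}{h^0(E)}\right).$$
(2) Every semi-stable bundle $E$ of rank $r$ on $X$ with $\mu(E)\leq g-1$ satisfies
$$h^0(E)\leq \frac{2\,r\,g}{\sqrt{\log_2 g}}.$$
(3) One has $c\,g/4\leq \Cliff_r(X)\leq (g-1)/2$.
\end{theorem}

Thus the main term of \eqref{eqBN} persists in all ranks up to a constant factor, and the Clifford indices grow linearly with the genus, uniformly in $r$ and $p$. When $k$ is uncountable, a very general curve has these properties for all $r$ at once. The constant $c$ is small and we do not compute it. In particular, we do not decide whether $\inf_r\Cliff_r(X)$ is asymptotic to $g/2$.

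For a vector bundle $E$ on a smooth curve, $\mu_{\max}(E)$ is the largest slope of a non-zero subsheaf. For a real number $x$, we write $x^+=\max(x,0)$.

Graphs are finite and connected. They have no loops but may have multiple edges, and $\sum_{uv}$ denotes a sum over the edges, the ends of the edge being $u$ and $v$.

If $K$ and $K'$ are subspaces of a finite dimensional vector space, we set
$$\delta(K,K')=\dim K+\dim K'-2\dim (K\cap K').$$

\section{Preliminaries}

\subsection{Semi-stable sheaves on stable curves}\label{subsecstable}

Let $X_0$ be a stable curve of genus $g\geq 2$ over $k$, with irreducible components $C_v$. We give $C_v$ the weight
$$\pi_v=\frac{\deg (\omega_{X_0}|_{C_v})}{2g-2},$$
so that $\pi_v>0$ and $\sum_v\pi_v=1$. Let $E$ be a torsion-free sheaf on $X_0$, that is, a coherent sheaf of pure dimension 1. If $r_v$ is its rank at the generic point of $C_v$, we set
$$\rk E=\sum_v\pi_vr_v,\qquad \deg E=\chi(E)+(g-1)\rk E,\qquad \mu(E)=\frac{\deg E}{\rk E}.$$
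The rank and the degree carry the same information as the Hilbert polynomial with respect to $\omega_{X_0}$. The sheaf $E$ is \emph{semi-stable} if $\deg E'\leq \mu(E)\rk E'$ for every subsheaf $E'$.

Recall from \cite[Part 8]{Se} the structure of $E$ at a node. If $\O$ is the completed local ring and $\O_1$, $\O_2$ are those of the two branches, the completed stalk of $E$ has the form
\begin{equation}\label{eqlocal}
\O^{\oplus s}\oplus \O_1^{\oplus (r_1-s)}\oplus \O_2^{\oplus (r_2-s)},\qquad 0\leq s\leq \min(r_1,r_2).
\end{equation}

\begin{lemma}\label{lemspecial}
Let $r\geq 1$, $d$ and $h$ be integers. Assume that some stable curve of genus $g$ over $k$ carries no semi-stable sheaf of rank $r$ and degree $d$ with $h^0\geq h$. Then a general smooth curve of genus $g$ carries none either.
\end{lemma}

\begin{proof}
Let $H$ be the Hilbert scheme of tricanonically embedded stable curves of genus $g$. It is irreducible and the smooth curves form a dense open subset \cite{DM}. By \cite[Theorem 4.1]{La} and its proof, the semi-stable sheaves with given Hilbert polynomial on the fibres of the universal curve are parameterized by an open subscheme $Q$ of a relative Quot-scheme, which has a good quotient that is projective over $H$.

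The condition $h^0\geq h$ defines a closed invariant subset of $Q$. Its image in the quotient is closed, hence so is its image in $H$. By assumption, this image is not the whole of $H$.
\end{proof}

\subsection{An upper bound for degrees of subbundles of $f_*E$}\label{subsecdirect}

We bound the subbundles of a direct image by filtering its pull-back. For the Frobenius morphism, this technique is found in \cite{JRXY} and \cite[Lemma 2.1]{Du}. We need it for the following separable covers.

Let $m_1,\dots,m_n$ be integers, each equal to 1 or 2, with sum $m$. Choose separable double covers $f_i:Y_i\to \P^1$, with $Y_i$ smooth of genus $m_i-1$. They exist in every characteristic, and after composing with automorphisms of $\P^1$ we may assume that their branch loci are pairwise disjoint. Let $f:Y\to \P^1$ be their fibre product, of degree $2^n$. The curve $Y$ is smooth, because at most one factor ramifies over a given point. It is connected, because each $f_i$ is totally ramified over a point where the other factors are \'etale.

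Let $R_i$ be the pull-back to $Y$ of the different divisor of $f_i$. Then
\begin{equation}\label{eqgenusY}
\deg R_i=2^nm_i,\qquad g_Y-1=2^{n-1}(m-2).
\end{equation}
For $I\subset\{1,\dots,n\}$, we write $R_I=\sum_{i\in I}R_i$ and $m_I=\sum_{i\in I}m_i$. We let $\sigma_I$ be the involution of $Y$ that exchanges the sheets of the factors indexed by $I$.

\begin{lemma}\label{lemdirect}
Let $E$ be a vector bundle of rank $r$ on $Y$ with $\mu_{\max}(E)\leq g_Y-1$. Every subbundle $P$ of $f_*E$ satisfies
$$\deg P+\rk P\leq 2^{n-1}\sqrt{n}\;r.$$
In particular, $h^0(E)\leq 2^{n-1}\sqrt{n}\,r$.
\end{lemma}

\begin{proof}
The divisor $Y_i\times_{\P^1}Y_i$ of $Y_i\times Y_i$ is the sum of the diagonal $\Delta_i$ and of the graph $\Gamma_i$ of the involution. These two curves meet along the different divisor, and there is an exact sequence
$$0\to \O_{\Gamma_i}(-\Delta_i)\to \O_{Y_i\times_{\P^1}Y_i}\to \O_{\Delta_i}\to 0$$
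whose terms are flat over $\P^1$. Taking the tensor product of these $n$ sequences over $\O_{\P^1}$, we obtain a filtration of $\O_{Y\times_{\P^1}Y}$ whose graded pieces are the line bundles $\O(-R_I)$ on the graphs of the $\sigma_I$. We tensor it with the pull-back of $E$ by the second projection and push it forward by the first. By flat base change, this gives a filtration of $f^*f_*E$ with graded pieces $(\sigma_I^*E)(-R_I)$, one for each $I$.

The induced filtration of $f^*P$ has graded pieces $P_I\subset(\sigma_I^*E)(-R_I)$, of ranks $r_I\leq r$. By \eqref{eqgenusY},
$$2^n\deg P=\sum_I\deg P_I\leq \sum_I r_I\,2^n\left(\frac m2-1-m_I\right).$$
Since $\rk P=\sum_I r_I$, it follows that
$$\deg P+\rk P\leq r\sum_I\left(\frac m2-m_I\right)^+=\frac r2\sum_I\left|\frac m2-m_I\right|.$$
The mean of $(m/2-m_I)^2$ over the $2^n$ subsets $I$ is $\frac14\sum_i m_i^2\leq n$, and the Cauchy--Schwarz inequality gives the first assertion.

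For the second, split $f_*E$ into line bundles and let $P$ be the sum of those of non-negative degree. Then $h^0(E)=\deg P+\rk P$.
\end{proof}

\subsection{Recollections on buildings and harmonic maps}\label{subsecbuilding}

Let $U$ be a vector space of dimension $N$ over a \emph{finite} field. We let $\B(U)$ denote the set of decreasing filtrations $b=(b^t)_{t\in\R}$ of $U$ that are exhaustive, separated and left continuous. A basis $(e_i)$ of $U$ and a vector $(\beta_i)\in\R^N$ determine the filtration $b^t=\langle e_i\,|\,\beta_i\geq t\rangle$, and the $\beta_i$ are called its weights. Each basis thus gives a copy of $\R^N$ in $\B(U)$, called an apartment.

Any two points lie in a common apartment, and the Euclidean distances of the apartments fit together into a distance $d$ on $\B(U)$. The resulting space is the product of $\R$ and of the Euclidean cone over the spherical building of $U$. It is a complete CAT(0) space \cite[II.3.14 and II.10A.4]{BH}, and it is a finite union of convex polyhedral cones, one for each flag.

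To a subspace $K\subset U$, we associate the point $[K]$ of $\B(U)$ with weight 1 on $K$ and weight 0 on $U/K$. Let $b$ be a filtration with weights $\beta_1,\dots,\beta_N$, whose distinct values are $t_1<\dots<t_l$. A computation in a common apartment gives
\begin{equation}\label{eqdist}
d([K],[K'])^2=\delta(K,K'),\qquad d([K],b)^2=\dim K-2w_b(K)+\sum_i\beta_i^2,
\end{equation}
where
\begin{equation}\label{eqweight}
w_b(K)=t_1\dim K+\sum_{j=2}^l(t_j-t_{j-1})\dim (K\cap b^{t_j}).
\end{equation}
Notice that $w_b(U)=\sum_i\beta_i$.

Let $\mathcal{T}$ be the set of isometry classes of tangent cones of $\B(U)$. Since $\B(U)$ is a finite polyhedral cone, $\mathcal{T}$ is finite, contains $\B(U)$ itself, and contains the tangent cones of its members. Each $T\in\mathcal{T}$ is a locally compact CAT(0) complex of dimension $N$, any two cells of which lie in a common flat $\R^N$. In particular, it is F-connected in the sense of \cite[Section 6]{GS}. We write $|y|$ for the distance from $y\in T$ to the apex. For $b\in T$, the logarithm map $\log_b$ from $T$ to its tangent cone at $b$ is 1-Lipschitz, and $|\log_by|=d(b,y)$.

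For a compact Riemannian manifold $\Sigma$, possibly with boundary, we use the Sobolev space $H^1(\Sigma,T)$ and the energy $\En(u)=\int_\Sigma|du|^2$ of \cite{GS} and \cite{KS}. The energy does not increase under composition with a 1-Lipschitz map, and it is lower semi-continuous for $L^2$ convergence. A sequence with $\En(u_i)$ and $\int|u_i|^2$ bounded has a subsequence that converges in $L^2$ \cite[Theorems 1.6.1 and 1.13]{KS}.

A map is \emph{minimizing} if it has the least energy among the maps with the same boundary values. An interior point of $\Sigma$ is \emph{regular} for a minimizing map $u$ if one of its neighbourhoods is mapped into a flat $\R^N$. Near such a point, $u$ is an ordinary harmonic map. The other interior points form the singular set $S(u)$.

\begin{theorem}[{\cite[Theorems 2.4 and 6.4]{GS}}]\label{thmGS}
Let $u:\Sigma\to T$ be a minimizing map into an F-connected complex, and let $\Sigma_1$ be a compact subdomain of the interior of $\Sigma$.\\
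(1) The map $u$ is Lipschitz on $\Sigma_1$, and $S(u)$ has Hausdorff codimension at least 2.\\
(2) There are Lipschitz functions $0\leq\psi_i\leq 1$, each vanishing near $S(u)\cap\Sigma_1$, such that $\psi_i\to 1$ at every regular point of $\Sigma_1$ and
$$\lim_{i\to\infty}\int_{\Sigma_1}|\nabla du|\,|d\psi_i|=0.$$
\end{theorem}

\section{Families of subspaces indexed by a graph}

Let $\mathbf{H}$ be the quaternionic hyperbolic plane, the symmetric space of ${\rm Sp}(2,1)$. It is an Einstein manifold of real dimension 8, and we scale its metric so that ${\rm Ric}(\xi,\xi)=-|\xi|^2$. It carries an invariant parallel 4-form $\Omega$, whose stabilizer in ${\rm GL}_8(\R)$ at each point is the subgroup ${\rm Sp}(2){\rm Sp}(1)$ of ${\rm SO}(8)$ \cite[Lemma 9.1]{Sa}.

We let an endomorphism $A$ of a tangent space act on forms as a derivation, and we write this action $A\cdot\Omega$. If $A\cdot\Omega=0$, then $A$ is skew-symmetric. We may therefore multiply $\Omega$ by a constant so that
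\begin{equation}\label{eqOmega}
|A|\leq|A\cdot\Omega|\quad\text{for every symmetric } A.
\end{equation}
In this section, $M$ is the quotient of $\mathbf{H}$ by a cocompact torsion-free lattice of ${\rm Sp}(2,1)$. The constant $|\Omega|$ does not depend on $M$.

\subsection{A Bochner inequality}

We use Corlette's formula \cite{Co} in the following pointwise form.

\begin{lemma}\label{lemBochner}
To every smooth map $\varphi$ from an open subset of $M$ to a Euclidean space, one can associate a vector field $Z(\varphi)$ such that
$$|d\varphi|^2\leq|\Omega|^2\,|\Delta\varphi|^2+\dv Z(\varphi).$$
It satisfies $|Z(\varphi)|\leq C\,|d\varphi|\,|\nabla d\varphi|$ for an absolute constant $C$, and it does not change when $\varphi$ is composed with an isometry.
\end{lemma}

\begin{proof}
Assume first that $\varphi$ is real valued. Let $\xi$ be its gradient and let $A=\nabla\xi$ be its Hessian, so that $\tr A=\Delta\varphi$. With $Z_1=A\xi-(\tr A)\xi$, the classical Bochner formula reads
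$$\dv Z_1=|A|^2-(\tr A)^2+{\rm Ric}(\xi,\xi).$$
Therefore
\begin{equation}\label{eqB1}
|\xi|^2\leq|A|^2-\dv Z_1.
\end{equation}

Since $\Omega$ and $*\Omega$ are parallel, one has $d(\iota_\xi\Omega)=A\cdot\Omega$ and $d(\iota_\xi{*\Omega})=A\cdot{*\Omega}$. In an orthonormal basis of eigenvectors of $A$, with eigenvalues $a_i$, the derivation $A$ multiplies a basic form $e^I$ by $\sum_{i\in I}a_i$. It follows that
$$A\cdot{*\Omega}=*\big((\tr A)\,\Omega-A\cdot\Omega\big).$$
Define $Z_2$ by $\iota_{Z_2}\vol=(\iota_\xi\Omega)\wedge(A\cdot{*\Omega})$. Taking the exterior derivative, we find
$$\dv Z_2=(\tr A)\langle A\cdot\Omega,\Omega\rangle-|A\cdot\Omega|^2\leq\tfrac12|\Omega|^2(\tr A)^2-\tfrac12|A\cdot\Omega|^2.$$
Together with \eqref{eqOmega} and \eqref{eqB1}, this gives the inequality for $Z(\varphi)=-Z_1-2Z_2$.

This vector field is bilinear in $\xi$ and $A$, with parallel coefficients. For a vector valued map, we add the contributions of the coordinates in an orthonormal frame. By bilinearity, the sum does not depend on the frame.
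\end{proof}

\subsection{A spectral gap for maps into $\B(U)$}

For $T\in\mathcal{T}$ and $\varphi\in L^2(M,T)$, we set
$$\Var(\varphi)=\min_{b\in T}\int_M d(\varphi,b)^2.$$
The square root of $\Var(\varphi)$ is the $L^2$ distance from $\varphi$ to the set of constant maps, so it is a 1-Lipschitz function of $\varphi$. The passage to tangent cones in the next proof is the one used for graphs by M.-T. Wang \cite{Wa} and by H. Izeki and S. Nayatani \cite{IN}. The integration by parts across the singular set is that of \cite[Section 7]{GS}.

\begin{proposition}\label{propgap}
For every $M$, every finite dimensional vector space $U$ over a finite field and every $\varphi\in H^1(M,\B(U))$, one has $\Var(\varphi)\leq|\Omega|^2\,\En(\varphi)$.
\end{proposition}

\begin{proof}
Fix $M$ and $U$. Let $\lambda$ be the infimum of $\En(\varphi)/\Var(\varphi)$ over all $T\in\mathcal{T}$ and all non-constant $\varphi\in H^1(M,T)$. It is enough to prove that $\lambda\geq|\Omega|^{-2}$.

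We first show that the infimum is attained. Given $\varphi$, let $b$ be a point that realizes $\Var(\varphi)$ and set $\varphi'=\log_b\circ\,\varphi$. Then $\En(\varphi')\leq\En(\varphi)$ and $\int|\varphi'|^2=\Var(\varphi)$. For $y$, $y'$ in the tangent cone at $b$, write $\langle y,y'\rangle=|y||y'|\cos\angle(y,y')$. The minimality of $b$ and the first variation formula give $\int\langle\varphi',y\rangle\leq 0$ for all $y$. Hence
$$\int_Md(\varphi',y)^2=\int_M\left(|\varphi'|^2-2\langle\varphi',y\rangle+|y|^2\right)\geq\int_M|\varphi'|^2,$$
which means that $\Var(\varphi')=\int|\varphi'|^2=\Var(\varphi)$.

Using the dilations of the cones and the finiteness of $\mathcal{T}$, we thus find a single $T\in\mathcal{T}$ and maps $\varphi_i:M\to T$ with $\Var(\varphi_i)=\int|\varphi_i|^2=1$ and $\En(\varphi_i)\to\lambda$. A subsequence converges in $L^2$ to a map $\varphi\in H^1(M,T)$ such that
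\begin{equation}\label{eqeigen}
\Var(\varphi)=\int_M|\varphi|^2=1,\qquad \En(\varphi)=\lambda.
\end{equation}
This map is not constant, so $\lambda>0$.

Now set $\alpha=\sqrt\lambda$ and $\Sigma=M\times[-1,2]$, and define
$$u:\Sigma\to T,\qquad u(x,t)=e^{\alpha t}\varphi(x).$$
We claim that $u$ is minimizing. By \eqref{eqeigen},
$$\En(u)=\int_{-1}^2 2\lambda\,e^{2\alpha t}\,dt=\alpha\,(e^{4\alpha}-e^{-2\alpha}).$$
Let $w\in H^1(\Sigma,T)$ have the same boundary values as $u$, and set $\rho(t)=\Var(w(\cdot,t))^{1/2}$. The $L^2$ distance between $w(\cdot,t)$ and $w(\cdot,t')$ is at most the integral of $\|\partial_tw\|_{L^2(M)}$ from $t$ to $t'$. Therefore $\rho$ is absolutely continuous and $\rho'(t)^2\leq\int_M|\partial_tw|^2$. By the definition of $\lambda$, one also has $\En(w(\cdot,t))\geq\lambda\rho(t)^2$ for almost all $t$. It follows that
$$\En(w)\geq\int_{-1}^2(\lambda\rho^2+\rho'^2)\,dt\geq\int_{-1}^2 2\alpha\rho\rho'\,dt=\alpha\big(\rho(2)^2-\rho(-1)^2\big)=\En(u),$$
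which proves the claim.

Near a regular point, $u$ is a harmonic map into $\R^N$. There, the curve $t\mapsto u(x,t)$ runs along a straight line, with arc length parameter $e^{\alpha t}|\varphi(x)|$. Indicating by a subscript $M$ the operators along the first factor, we obtain
$$|\Delta_Mu|=|\partial_t^2u|=\lambda e^{\alpha t}|\varphi|.$$
Apply Lemma \ref{lemBochner} on each slice. Two local representations of $u$ as a map into $\R^N$ differ by an isometry. The lemma therefore gives a well-defined smooth vector field $Z$ on the regular set, tangent to the slices, such that
$$e^{2\alpha t}|d\varphi|^2\leq|\Omega|^2\lambda^2e^{2\alpha t}|\varphi|^2+\dv_MZ,\qquad |Z|\leq C\,|du|\,|\nabla du|.$$

Take $\Sigma_1=M\times[0,1]$ in Theorem \ref{thmGS}, multiply this inequality by $\psi_i$ and integrate over $\Sigma_1$. Because the slices are closed manifolds and $\psi_i$ vanishes near the singular set,
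$$\left|\int_{\Sigma_1}\psi_i\dv_MZ\right|\leq C\,\sup_{\Sigma_1}|du|\int_{\Sigma_1}|\nabla du|\,|d\psi_i|,$$
and this tends to 0. The singular set has measure zero, so the other two terms converge by dominated convergence. Using \eqref{eqeigen} and dividing by $\int_0^1e^{2\alpha t}dt$, we find $\lambda\leq|\Omega|^2\lambda^2$. Since $\lambda>0$, the proposition follows.
\end{proof}

\subsection{From manifolds to graphs}

\begin{proposition}\label{propgraphs}
There are an absolute integer $D$ and, for each $g\geq 2$, a graph $G_g$ with first Betti number $g$, such that\\
(1) every vertex of $G_g$ has valence between 3 and $D$;\\
(2) for every finite dimensional vector space $U$ over a finite field and every family $(a_v)$ of points of $\B(U)$ indexed by the vertices, there is $b\in\B(U)$ with
$$\sum_vd(a_v,b)^2\leq D\sum_{uv}d(a_u,a_v)^2.$$
\end{proposition}

\begin{proof}
By \cite{Bo}, ${\rm Sp}(2,1)$ contains a cocompact torsion-free arithmetic lattice $\Gamma$. After restricting scalars and passing to a subgroup of finite index, we may assume that $\Gamma\subset{\rm GL}_l(\Z)$ for some $l$. Let $\Gamma_j$ be the kernel of reduction modulo $3^j$ and let $M_j=\Gamma_j\backslash\mathbf{H}$. The degree of $M_j\to M_0$ tends to infinity, while that of $M_{j+1}\to M_j$ is at most $L=3^{l^2}$.

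Fix a smooth triangulation of $M_0$ and a total order on its vertices. Lift the triangulation to $M_j$, so that the vertices of each simplex are ordered, and let $G^j$ be the 1-skeleton. Its valences are at least 3 and are bounded independently of $j$. In what follows, $C_1,C_2,\dots$ depend only on the triangulated manifold $M_0$.

Given a family $(a_v)$ indexed by the vertices of $G^j$, we extend it to a map $\varphi:M_j\to\B(U)$ by induction on the skeleta. Let $\tau$ be a simplex with first vertex $v_0$, and let $y$ be a point of the opposite face. We send $(1-s)v_0+sy$ to the point at parameter $s\in[0,1]$ on the geodesic from $a_{v_0}$ to $\varphi(y)$. This is compatible with passing to faces.

Let $\ell_\tau$ be the largest distance between the images of two vertices of $\tau$. Balls being convex, $\varphi(\tau)$ lies within $\ell_\tau$ of each of these images. For $s\leq s'$, convexity of the distance gives
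$$d\big(\varphi((1-s)v_0+sy),\,\varphi((1-s')v_0+s'y')\big)\leq s\,d(\varphi(y),\varphi(y'))+(s'-s)\ell_\tau.$$
By induction on the dimension, $\varphi$ is therefore $C_1\ell_\tau$-Lipschitz on $\tau$. Summing over the simplices of dimension 8, we obtain
$$\En(\varphi)\leq C_2\sum_\tau\ell_\tau^2\leq C_3\sum_{uv}d(a_u,a_v)^2.$$
Let $b$ realize $\Var(\varphi)$. If $v$ is a vertex of a simplex $\tau$ of dimension 8, then
$$d(a_v,b)^2\leq 2\ell_\tau^2+\frac{2}{\vol\tau}\int_\tau d(\varphi,b)^2.$$
We sum over $v$ and apply Proposition \ref{propgap}. This proves (2) for $G^j$, with a constant $C_4$.

Let $e_j$ be the number of edges of $G^j$. If $g\geq e_0$, take the largest $j$ such that $e_j\leq g$. Then $b_1(G^j)\leq g<Le_j$. We can thus raise the first Betti number to $g$ by adding at most $L$ parallel copies of each edge. This preserves (2) and keeps the valences bounded.

For the finitely many $g<e_0$, we join two vertices by $g+1$ edges, and (2) holds with $b$ equal to one of the two points $a_v$.
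\end{proof}

Let $\nu_v$ be the valence of the vertex $v$ of $G_g$. We set
\begin{equation}\label{eqpi}
\pi_v=\frac{\nu_v-2}{2g-2},\qquad\text{so that}\qquad 0<\pi_v\leq\frac Dg\quad\text{and}\quad\sum_v\pi_v=1.
\end{equation}

\begin{definition}
Let $U\neq 0$ be a finite dimensional vector space. A family $(K_v)$ of subspaces of $U$, indexed by the vertices of $G_g$, is \emph{semi-stable of density} $\theta$ if
$$\sum_v\pi_v\dim(K_v\cap U')\leq\theta\dim U'$$
for every subspace $U'\subset U$, with equality for $U'=U$.
\end{definition}

\begin{corollary}\label{corsubspaces}
Let $U$ be a vector space over $k$, and let $(K_v)$ be a semi-stable family of density $\theta$ in $U$. Then
$$\theta(1-\theta)\dim U\leq\frac{D^2}{g}\sum_{uv}\delta(K_u,K_v).$$
\end{corollary}

\begin{proof}
For given $g$ and $\dim U$, the counterexamples form a constructible subset, defined over the prime field, of a finite union of products of Grassmannians. We may therefore assume that $k=\overline{\F}_p$. The family is then defined over a finite field, over which it is still semi-stable, and we work over that field.

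Let $b\in\B(U)$ have weights $\beta_i$. By \eqref{eqweight} and semi-stability,
$$\sum_v\pi_vw_b(K_v)\leq\theta\,w_b(U)=\theta\sum_i\beta_i.$$
It now follows from \eqref{eqdist} that
$$\sum_v\pi_v\,d([K_v],b)^2\geq\theta\dim U+\sum_i(\beta_i^2-2\theta\beta_i)\geq\theta(1-\theta)\dim U.$$
We take for $b$ the point given by Proposition \ref{propgraphs} for $a_v=[K_v]$, and we use \eqref{eqdist} and \eqref{eqpi}.
\end{proof}

\begin{remark}\label{rkexpanders}
The graphs $G_g$ cannot be replaced by an arbitrary family of expanders. Let $P\in\F_p[t]$ be irreducible of degree $2m$, and let $\Lambda={\rm SL}_3(\F_p[t]/P)$. The Cayley graphs of these groups, for the generators $1+E_{ij}$ and $1+tE_{ij}$, are expanders because ${\rm SL}_3(\F_p[t])$ has Kazhdan's property (T).

Consider the $\F_p$-vector space $U=(\F_p[t]/P)^3$ and the subspace $K$ of triples of polynomials of degree less than $m$. The family $(\gamma K)_{\gamma\in\Lambda}$ is semi-stable of density $1/2$ over $k$. Indeed, its maximal destabilizing subspace is $\Lambda$-invariant and defined over $\F_p$, and $\Lambda$ is transitive on $U\setminus\{0\}$. Adjacent subspaces satisfy $\delta\leq 2$. So the right-hand side in Corollary \ref{corsubspaces} stays bounded, whereas the left-hand side is $3m/2$.
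\end{remark}

\section{Two special curves}

\subsection{Curves arising from double covers}

\begin{proposition}\label{propdouble}
Let $g\geq 5$, and let $n\geq 3$ be the largest integer such that $2^{n-1}(n-2)\leq g-1$. There is a stable curve of genus $g$ over $k$ on which every semi-stable sheaf $E$ with $\mu(E)\leq g-1$ satisfies
$$h^0(E)\leq\frac{\sqrt n+1}{n-2}\,(g-1)\rk E.$$
\end{proposition}

\begin{proof}
Set $m=\lfloor(g-1)/2^{n-1}\rfloor+2$. By the choice of $n$, one has $n\leq m<2n$, so $m$ is a sum of $n$ integers equal to 1 or 2. Let $Y$ be the corresponding curve of Subsection \ref{subsecdirect}. By \eqref{eqgenusY}, $0\leq g-g_Y<2^{n-1}$. Identifying $g-g_Y$ disjoint pairs of points of $Y$, we obtain an irreducible stable curve $X_0$ of genus $g$, with normalization $\nu:Y\to X_0$.

Let $E$ be a semi-stable sheaf of rank $r$ on $X_0$ with $\mu(E)\leq g-1$. At each node, replace the free summands in \eqref{eqlocal} by the maximal ideal of $\O$. This defines a subsheaf of $E$ of colength at most $r(g-g_Y)$, of the form $\nu_*E_1$ for a vector bundle $E_1$ on $Y$. For every subsheaf $E'$ of $E_1$, semi-stability gives $\chi(E')=\chi(\nu_*E')\leq 0$. In other words, $\mu_{\max}(E_1)\leq g_Y-1$, and Lemma \ref{lemdirect} yields
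$$h^0(E)\leq h^0(E_1)+r(g-g_Y)\leq 2^{n-1}(\sqrt n+1)\,r.$$
It remains to use $2^{n-1}\leq(g-1)/(n-2)$.
\end{proof}

\subsection{Graph curves}

We now let $X_0$ be a nodal curve whose components $C_v$ are projective lines and whose dual graph is $G_g$. (For trivalent graphs, these are the graph curves of \cite{BE}.) It is stable of genus $g$, and the weights of Subsection \ref{subsecstable} are those of \eqref{eqpi}.

Let $E$ be a torsion-free sheaf on $X_0$ and let $V$ be a non-zero subspace of $H^0(E)$. We denote by $K_v(V)$ the space of sections in $V$ that vanish at the generic point of $C_v$, and by $c_v(V)$ its codimension in $V$.

\begin{lemma}\label{lemgenerated}
The subsheaf $E'$ of $E$ generated by $V$ satisfies
$$\sum_{uv}\delta(K_u(V),K_v(V))\leq D\deg E'$$
and
$$\rk E'\leq\sum_v\pi_vc_v(V)\leq\rk E'+\frac Dg\deg E'.$$
\end{lemma}

\begin{proof}
We drop $V$ from the notation. Let $E'_v$ be the restriction of $E'$ to $C_v$ modulo torsion. It is a vector bundle on $\P^1$ generated by $V$, of rank $r_v$ and degree $d_v\geq 0$. The space $V/K_v$ is the image of $V$ in $H^0(E'_v)$, so
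\begin{equation}\label{eqcv}
r_v\leq c_v\leq r_v+d_v.
\end{equation}

By \eqref{eqlocal}, there is an exact sequence
$$0\to E'\to\bigoplus_vE'_v\to\bigoplus_{uv}Q_{uv}\to 0,$$
where $Q_{uv}$ is a vector space of dimension $s_{uv}\leq\min(r_u,r_v)$ placed at the corresponding node, and each of $E'_u$ and $E'_v$ maps onto it. Since $(g-1)\rk E'=\sum_v(\nu_v/2-1)r_v$, taking Euler characteristics gives
\begin{equation}\label{eqdeg}
\deg E'=\sum_vd_v+\frac12\sum_{uv}(r_u+r_v-2s_{uv}).
\end{equation}
All the terms on the right are non-negative. The second assertion now follows from \eqref{eqcv} and \eqref{eqpi}.

The maps $V\to Q_{uv}$ obtained through $E'_u$ and through $E'_v$ agree up to sign, and they are surjective. Their common kernel has codimension $s_{uv}$ and contains $K_u+K_v$. Hence
$$\delta(K_u,K_v)=2\dim(K_u+K_v)-\dim K_u-\dim K_v\leq c_u+c_v-2s_{uv}.$$
Summing over the edges and using \eqref{eqcv}, we find
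$$\sum_{uv}\delta(K_u,K_v)\leq\sum_v\nu_vd_v+\sum_{uv}(r_u+r_v-2s_{uv}).$$
By \eqref{eqdeg}, this is at most $D\deg E'$.
\end{proof}

\begin{proposition}\label{propgraphcurve}
Every semi-stable sheaf $E$ on $X_0$ with $h^0(E)\neq 0$ satisfies
$$\mu(E)\geq\frac{g}{D^3+D}\left(1-\frac{\rk E}{h^0(E)}\right).$$
\end{proposition}

\begin{proof}
Write $r=\rk E$, $\mu=\mu(E)$ and $h=h^0(E)$. By \eqref{eqdeg}, a subsheaf generated by sections has non-negative degree, so $\mu\geq 0$. We may thus assume that $h>r$.

For a non-zero subspace $V$ of $H^0(E)$, set
$$\sigma(V)=\frac{1}{\dim V}\sum_v\pi_vc_v(V).$$
This is positive because $E$ is torsion-free, and it takes finitely many values. Choose $V$ where it reaches its minimum $\sigma$.

For $0\neq V'\subset V$, one has $K_v(V')=K_v(V)\cap V'$, whence
$$\sum_v\pi_v\dim(K_v(V)\cap V')=(1-\sigma(V'))\dim V'\leq(1-\sigma)\dim V',$$
with equality for $V'=V$. So the family $(K_v(V))$ is semi-stable of density $1-\sigma$ in $V$. Let $E'$ be the subsheaf generated by $V$. Corollary \ref{corsubspaces}, Lemma \ref{lemgenerated} and the semi-stability of $E$ give
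$$\sigma(1-\sigma)\dim V\leq\frac{D^3}{g}\deg E'\leq\frac{D^3}{g}\,\mu\rk E'\leq\frac{D^3}{g}\,\mu\,\sigma\dim V.$$
Therefore $\sigma\geq 1-D^3\mu/g$.

Now apply Lemma \ref{lemgenerated} to the whole space $H^0(E)$. The subsheaf it generates has rank at most $r$ and degree at most $\mu r\leq\mu h$. By the minimality of $\sigma$,
$$\left(1-\frac{D^3\mu}{g}\right)h\leq\sum_v\pi_vc_v(H^0(E))\leq r+\frac Dg\,\mu h.$$
Dividing by $h$, we obtain $1-r/h\leq(D^3+D)\mu/g$.
\end{proof}

\section{The general curve: proof of Theorem \ref{thmmain}}

We set $c=1/(D^3+D)$. This constant depends only on the triangulated manifold $M_0$, and not on $p$, $g$ or $r$. The integer $n$ of Proposition \ref{propdouble} is asymptotic to $\log_2g$. We can therefore choose an absolute $g_0\geq 5$ such that, for all $g\geq g_0$,
\begin{equation}\label{eqg0}
\frac{\sqrt n+1}{n-2}\leq\frac{2}{\sqrt{\log_2g}}\leq\frac c8.
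\end{equation}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Fix $g\geq g_0$ and $r\geq 1$. A semi-stable bundle of rank $r$ that violates (1) or (2) has a degree $d$ with $0\leq d\leq r(g-1)$. For each such $d$, either violation is a condition of the form $h^0(E)\geq h$. By Proposition \ref{propgraphcurve}, there is a stable curve of genus $g$ on which no semi-stable sheaf violates (1). By Proposition \ref{propdouble} and \eqref{eqg0}, there is one on which no semi-stable sheaf violates (2). Lemma \ref{lemspecial} thus provides finitely many dense open subsets of the moduli space of smooth curves, and (1) and (2) hold on their intersection.

Let $X$ lie in this intersection, and let $E$ be a semi-stable bundle of rank $r$ on $X$ with $\mu(E)\leq g-1$ and $h^0(E)\geq 2r$. Then (1) gives $\mu(E)\geq cg/2$, while (2) and \eqref{eqg0} give $h^0(E)/r\leq cg/8$. Hence
$$\Cliff(E)\geq\frac{cg}{2}-\frac{cg}{4}=\frac{cg}{4}.$$
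This is the lower bound in (3). The upper bound was noted in the introduction.
\end{proof}

\begin{remark}
The same proof, with the same constants, applies in characteristic 0. Indeed, for given $g$ and $\dim U$, the counterexamples to Corollary \ref{corsubspaces} form a constructible subset of a scheme of finite type over $\Z$. This subset has no point over any $\overline{\F}_p$, so it is empty. No other step depends on the characteristic.
\end{remark}

\begin{thebibliography}{JRXY}

\bibitem[AGL]{AGL} C. Arezzo, A. Ghigi, A. Loi, \emph{Stable bundles and the first eigenvalue of the Laplacian}, J. Geom. Anal. 17 (2007).

\bibitem[BF]{BF} B. Bakker, G. Farkas, \emph{The Mercat conjecture for stable rank 2 vector bundles on general curves}, Amer. J. Math. 140 (2018).

\bibitem[BE]{BE} D. Bayer, D. Eisenbud, \emph{Graph curves}, Adv. Math. 86 (1991).

\bibitem[Bo]{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

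\bibitem[BGN]{BGN} L. Brambila-Paz, I. Grzegorczyk, P. E. Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. 6 (1997).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[Co]{Co} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[CKK]{CKK} G. Cornelissen, F. Kato, J. Kool, \emph{A combinatorial Li--Yau inequality and rational points on curves}, Math. Ann. 361 (2015).

\bibitem[DM]{DM} P. Deligne, D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Du]{Du} L. Ducrohet, \emph{Frobenius inverse image of the semi-stable boundary in the moduli space of vector bundles}, arXiv preprint (2009).

\bibitem[FO]{FO} G. Farkas, A. Ortega, \emph{The maximal rank conjecture and rank two Brill--Noether theory}, Pure Appl. Math. Q. 7 (2011).

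\bibitem[FL]{FL} S. Feyzbakhsh, C. Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. 27 (2021).

\bibitem[GS]{GS} M. Gromov, R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem[IN]{IN} H. Izeki, S. Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005).

\bibitem[JRXY]{JRXY} K. Joshi, S. Ramanan, E. Z. Xia, J.-K. Yu, \emph{On vector bundles destabilized by Frobenius pull-back}, Compos. Math. 142 (2006).

\bibitem[KS]{KS} N. Korevaar, R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

\bibitem[LMN]{LMN} H. Lange, V. Mercat, P. E. Newstead, \emph{On an example of Mukai}, Glasg. Math. J. 54 (2012).

\bibitem[LN]{LN} H. Lange, P. E. Newstead, \emph{Clifford indices for vector bundles on curves}, in: Affine flag manifolds and principal bundles, Birkh\"auser, 2010.

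\bibitem[La]{La} A. Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004).

\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982).

\bibitem[Me]{Me} V. Mercat, \emph{Clifford's theorem and higher rank vector bundles}, Internat. J. Math. 13 (2002).

\bibitem[Os]{Os} B. Osserman, \emph{A simple characteristic-free proof of the Brill--Noether theorem}, Bull. Braz. Math. Soc. 45 (2014).

\bibitem[Sa]{Sa} S. Salamon, \emph{Riemannian geometry and holonomy groups}, Pitman Res. Notes Math. 201, Longman, 1989.

\bibitem[Se]{Se} C. S. Seshadri, \emph{Fibr\'es vectoriels sur les courbes alg\'ebriques}, Ast\'erisque 96 (1982).

\bibitem[Vi]{Vi} N. Vilches, \emph{Weak stability conditions on coherent systems of genus four curves}, arXiv:2602.12076 (2026).

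\bibitem[Wa]{Wa} M.-T. Wang, \emph{Generalized harmonic maps and representations of discrete groups}, Comm. Anal. Geom. 8 (2000).

\end{thebibliography}

\end{document}
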